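\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\W{\mathbb{W}}
\def\one{{\bf 1}}
\def\gv{{\bf g}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\e{\varepsilon}
\def\s{\sigma}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\Ave}{Ave}

\begin{document}
\title{Combinatorics of the empirical central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for a class of real valued functions to obey the central limit theorem under a given distribution. The class must be pregaussian, and the total margin with which it can shatter a sample of size $n$, one scale after another, must be $o(\sqrt n)$. A combinatorial criterion of this kind was known for classes of sets. The same quantity decides every power rate slower than $n^{-1/2}$ in the uniform law of large numbers, and it gives the order of the expected supremum of every symmetric $p$-stable process, $1<p<2$. The proofs rest on a Sauer--Shelah type inequality for random coordinate projections, which also strengthens the bound of Rudelson and Vershynin on Gaussian processes.
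\end{abstract}

\section{Introduction}

This paper identifies the combinatorial obstruction to the central limit theorem for empirical processes. It continues the study, begun by Vapnik and Chervonenkis, of how shattering governs the limit theorems of probability. Our starting point is the work of Rudelson and Vershynin \cite{RV}.

Let $X_1,X_2,\ldots$ be independent points with law $\mu$ on a space $\Omega$. Unless stated otherwise, $F$ is a nonempty countable class of measurable functions on $\Omega$, bounded in $L_2(\mu)$. Countability is the usual way to avoid questions of measurability. Write $\mu f=\int f\,d\mu$. The class is {\em $\mu$-Donsker} if the process $n^{-1/2}\sum_{i\le n}(f(X_i)-\mu f)$ converges in law in $\ell_\infty(F)$ to a tight Gaussian limit. It is {\em $\mu$-pregaussian} if a candidate for the limit exists, that is, if the Gaussian process with the same covariance has a version with bounded paths that are uniformly continuous in its own $L_2$ metric. Pregaussian classes are completely described by Talagrand's majorizing measure theorem \cite{T21}. A pregaussian class need not be Donsker, and the problem is to say what else can go wrong.

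Let $A$ be a nonempty subset of $\R^I$. Given a finite set $\s\subseteq I$, a level $h\in\R^\s$ and a margin $t>0$, put
\begin{equation}\label{Atheta}
A_\theta=\{x\in A:\ \theta_i\,(x(i)-h(i))\ge t/2\ \text{ for all } i\in\s\},
\qquad \theta\in\{-1,1\}^\s .
\end{equation}
The set $\s$ is {\em $t$-shattered} by $A$ if, for some $h$, all the sets $A_\theta$ are nonempty. The {\em combinatorial dimension} $v(A,t)$ is the supremum of the sizes of such sets.

One line of research asks for limit theorems that hold for all $\mu$ at once. Following work of Dudley (see \cite{Du}), Talagrand \cite{T92,T03} and Mendelson and Vershynin \cite{MV}, it was proved in \cite{RV} that for uniformly bounded classes
\begin{equation}\label{RV donsker}
\int_0^\infty\!\sqrt{v(F,t)}\,dt<\infty\ \Rightarrow\ F\text{ is uniform Donsker}\ \Rightarrow\ v(F,t)=O(t^{-2}).
\end{equation}
Recent papers \cite{AMMSW,AHMW} find the optimal scale in distribution-free bounds.

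A second line fixes $\mu$ and asks for exact criteria in terms of the trace of the class on the sample,
\[
F|_n=\{(f(X_i))_{i\le n}:\ f\in F\}\subseteq\R^n .
\]
Talagrand \cite{T87a} characterized the uniform law of large numbers by shattering. For classes of {\em sets}, Gin\'e and Zinn \cite{GZ84} and Talagrand \cite{T88} settled the central limit theorem. Such a class is Donsker if and only if it is pregaussian and the logarithm of the cardinality of $F|_n$, or alternatively $v(F|_n,1)$, is $o(\sqrt n)$ in probability. For classes of functions, the exact criteria known to us are of another nature. They assert that the class or its trace splits into a part controlled by chaining and a part that is small in $\ell_1$; see Talagrand \cite{T87b}, Bednorz and Lata{\l}a \cite{BL}, and Bednorz and Martynek \cite{BM}. They do not exhibit a configuration that is responsible for a failure of the theorem.

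The combinatorial dimension alone cannot supply such a configuration. We shall construct two uniformly bounded pregaussian classes that $t$-shatter exactly the same sets for every $t$, and only one of which is Donsker (Proposition \ref{example}). What matters is whether shattering at different scales can take place {\em in succession}. Below, $P_\s$ denotes the coordinate projection onto $\R^\s$.

\begin{definition}
A {\em cascade} in $A\subseteq\R^I$ is a finite tree, defined recursively as follows. Its root carries a margin $t>0$, a finite (possibly empty) set $\s\subseteq I$ and a level $h$ for which all the sets \eqref{Atheta} are nonempty. To each $\theta$ one attaches either nothing or a cascade in $P_{I\setminus\s}A_\theta$ whose root has margin at most $t/2$.

Starting from the root and choosing all signs independently and uniformly, one obtains a random branch. It passes through disjoint sets $\s_1,\s_2,\ldots$ with margins $t_1,t_2,\ldots$ The {\em shattering content} of $A$ is
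\[
\sh(A)=\sup\ \E\sum_k t_k|\s_k|,
\]
where the supremum is over all cascades in $A$.
\end{definition}

Thus one shatters a set, keeps the functions that realize a given pattern on it, uses them to shatter new points with a smaller margin, and continues. Since the margins at least halve at each step,
\begin{equation}\label{sh vs v}
\sup_{t>0}\,t\,v(A,t)\ \le\ \sh(A)\ \le\ 2\int_0^\infty v(A,t)\,dt .
\end{equation}
In particular, the shattering content of a subset of $\{0,1\}^I$ is within a factor $2$ of its Vapnik--Chervonenkis dimension. Our main result is the following.

\begin{theorem}[Central Limit Theorem]\label{clt}
A class $F$ is $\mu$-Donsker if and only if it is $\mu$-pregaussian and
\[
\frac{\sh(F|_n)}{\sqrt n}\to0\quad\text{in probability.}
\]
\end{theorem}

No envelope, regularity or convexity is assumed, and neither of the two conditions implies the other. For classes of sets, this is the theorem of Gin\'e, Zinn and Talagrand. Applied to a countable weak$^*$ dense subset of the dual ball, it is a criterion for the central limit theorem in an arbitrary separable Banach space. It also shows that, away from the boundary case, the gap in \eqref{RV donsker} is a purely Gaussian matter.

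\begin{corollary}\label{gap}
Let $F$ be uniformly bounded, with $v(F,t)=o(t^{-2})$ as $t\to0$. Then, for every $\mu$, the class $F$ is $\mu$-Donsker if and only if it is $\mu$-pregaussian.
\end{corollary}

We do not obtain a purely combinatorial description of uniform Donsker classes; their Gaussian description is in \cite{GZ91}.

Theorem \ref{clt} has a quantitative form. Let $\e_i$ be independent symmetric signs, independent of the sample. Let $\W$ be the isonormal Gaussian process on $L_2(\mu)$. Put
\[
R_n(F)=\E\sup_{f\in F}\sum_{i\le n}\e_if(X_i),\qquad
S_n(F)=\E\sh(F|_n),\qquad
G(F)=\E\sup_{f\in F}\W(f).
\]
Throughout, $C,C_0,\ldots$ are positive absolute constants, and $\asymp$ means equivalence up to such a constant.

\begin{theorem}\label{averages}
For every class $F$ and every $n\ge1$,
\begin{align}
\tfrac12S_n(F)\ \le\ R_n(F)\ &\le\ C\sum_{1\le2^j\le n}(n/2^j)^{1/2}\,S_{2^j}(F),\label{R1}\\
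R_n(F)\ &\le\ C\sqrt n\,G(F)+C\sum_{1\le2^j\le n}(n/2^j)^{1/4}\,S_{2^j}(F).\label{R2}
\end{align}
Consequently,
\begin{equation}\label{R3}
\sup_n\frac{R_n(F)}{\sqrt n}\ \asymp\ G(F)+\sup_n\frac{S_n(F)}{\sqrt n}.
\end{equation}
\end{theorem}

For rates slower than that of the central limit theorem, the Gaussian term plays no role.

\begin{corollary}[Rates in the Law of Large Numbers]\label{rates}
Let $1/2<\alpha\le1$. Then
\[
\E\sup_{f\in F}\Big|\sum_{i\le n}(f(X_i)-\mu f)\Big|=O(n^\alpha)
\quad\Longleftrightarrow\quad S_n(F)=O(n^\alpha).
\]
The same is true with $o$ in place of $O$.
\end{corollary}

The case $o(n)$ is a form of Talagrand's theorem on Glivenko--Cantelli classes \cite{T87a}.

Inequality \eqref{R1} comes from a statement about an arbitrary bounded set $T\subset\R^n$. Write $g(T)=\E\sup_{x\in T}\langle\gv,x\rangle$, where $\gv$ is a standard Gaussian vector. Let
\[
S(T,p)=\E\sh(P_\s T),
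\]
where $\s$ is a random set of density $p$: it contains each coordinate independently with probability $p$.

\begin{theorem}\label{gaussian}
For every nonempty bounded set $T\subset\R^n$,
\[
g(T)\le C\sum_{j\ge0}2^{j/2}\,S(T,2^{-j}).
\]
\end{theorem}

By \eqref{sh vs v}, $S(T,p)\le2\int_0^\infty\min(v(T,t),pn)\,dt$. Since $\sum_j2^{j/2}\min(v,2^{-j}n)\le C\sqrt{nv}$, Theorem \ref{gaussian} contains the bound
\[
g(T)\le C\sqrt n\int_0^\infty\sqrt{v(T,t)}\,dt
\]
of Rudelson and Vershynin \cite[Theorem 6.5]{RV}, and gives a new proof of it. The gain is that only shattering inside {\em random} sets of coordinates is charged. For the cube $[-1,1]^k\times\{0\}^{n-k}$, for example, Theorem \ref{gaussian} gives the correct order $k$, while the integral gives $\sqrt{nk}$.

For stable processes the bound becomes an equivalence. Let $1<p<2$. Let $\Gamma_1<\Gamma_2<\cdots$ be the points of a unit rate Poisson process on $(0,\infty)$, independent of the $X_i$ and $\e_i$. Every symmetric $p$-stable process with a countable index set has a LePage representation
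\[
Y_f=\sum_{i\ge1}\e_i\,\Gamma_i^{-1/p}f(X_i),\qquad f\in F,
\]
for some $\mu$ and some countable $F\subset L_p(\mu)$; see \cite{ST}. Here $F$ need not lie in $L_2(\mu)$.

\begin{theorem}\label{stable}
Let $A=\{(\Gamma_i^{-1/p}f(X_i))_{i\ge1}:f\in F\}\subset\R^\N$. Then
\[
\tfrac12\,\E\sh(A)\ \le\ \E\sup_{f\in F}Y_f\ \le\ \frac C{2-p}\,\E\sh(A).
\]
\end{theorem}

Thus the size of a stable process is determined by how much its jumps can be shattered. The description in \cite{BM}, by contrast, is through decompositions.

Section \ref{s:method} states the combinatorial inequality on which everything depends. It is proved at one scale in Section \ref{s:one} and at all scales in Section \ref{s:all}. Section \ref{s:processes} applies it to random processes and proves Theorems \ref{averages}, \ref{gaussian} and \ref{stable}. Section \ref{s:limit} contains the limit theorems and the examples.

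\section{The Method}\label{s:method}

Bounds for entropy in the supremum norm by the combinatorial dimension contain logarithms of $n$; see \cite{ABCH,RV}. Such factors rule out a necessary and sufficient condition. They appear when there are very many shattered sets. In that case, however, some shattered set should survive inside a sparse random set of coordinates. Our idea is to replace the logarithms by information about such random sets.

We measure entropy by Talagrand's functional. An {\em admissible sequence} for a finite set $T$ is a sequence of partitions $(\cA_m)_{m\ge0}$, each refining the previous one, with $\cA_0=\{T\}$ and $|\cA_m|\le2^{2^m}$. Let $\cA_m(x)$ be the cell containing $x$. For finite $T\subset\R^n$, put
\[
\gamma_1(T)=\min\ \max_{x\in T}\sum_{m\ge0}2^m\diam_\infty\cA_m(x),
\]
where the minimum is over admissible sequences. We may assume that the cells are singletons as soon as $2^{2^m}\ge|T|$, so there are finitely many sequences to consider. For an infinite set, $\gamma_1$ will mean the supremum over its finite subsets.

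This functional does not increase when we pass to subsets or coordinate projections. Moreover,
\begin{equation}\label{gamma rules}
\begin{gathered}
\diam_\infty T\le\gamma_1(T)\le C\log(2|T|)\diam_\infty T,\\
\gamma_1(T_1+T_2)\le3\gamma_1(T_1)+3\gamma_1(T_2).
\end{gathered}
\end{equation}
For the last inequality, fix one representation of each point of $T_1+T_2$, and use at step $m\ge1$ the product of the two partitions of step $m-1$.

We need a weighted shattering content. For $\xi\in[0,\infty)^I$ write $\xi(\s)=\sum_{i\in\s}\xi_i$, and let
\[
\sh_t(A;\xi)=\sup\ \E\sum_kt_k\,\xi(\s_k),
\]
where the supremum is over cascades with $t_1\le t$. We omit the subscript when $t=\infty$. From now on, $U_i$ are independent and uniform on $(0,1)$, and
\begin{equation}\label{weights}
J_i=\lfloor\log_2(1/U_i)\rfloor,\qquad\xi_i=2^{J_i/4}.
\end{equation}
Thus $\{i:J_i\ge j\}$ is a random set of density $2^{-j}$.

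\begin{theorem}\label{main}
For every nonempty finite set $T\subset\R^n$ and the weights \eqref{weights},
\[
\tfrac15\sh(T)\ \le\ \gamma_1(T)\ \le\ C\,\E\sh(T;\xi)\ \le\ C\sum_{j\ge0}2^{j/4}S(T,2^{-j}).
\]
\end{theorem}

The terms with $j>0$ are needed. If $T$ is the coordinate basis, then $\sh(T)\le2$ while $\gamma_1(T)\asymp\log n$. For the central limit theorem, what matters is that the exponent $1/4$ is smaller than $1/2$. If the content of a sample of size $n$ is $o(\sqrt n)$, the sum on the right is then also $o(\sqrt n)$.

Several earlier ideas enter the proof. Counting shattered sets and gluing them goes back to Pajor \cite{Pa} and Alon et al.\ \cite{ABCH}, and is central in \cite{MV,RV}. Using their number as a potential, one coordinate at a time, is inspired by \cite{AHHM}. Estimating the size of a family by its maximal random weight is an idea of Barvinok and Samorodnitsky \cite{BS}. Section \ref{s:all} follows Talagrand's greedy partitioning scheme \cite{T21}, in the form with labels presented in \cite{vH}. Cascades are related to the separating trees of \cite{MV,RV} and to the trees used in online regression \cite{AHKKV}. Those trees split one coordinate at a time, whereas a cascade shatters a whole set at each scale. This difference is what gives the upper bound in \eqref{sh vs v}.

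\paragraph{Elementary properties}
Write $b(A)=\E\sup_{x\in A}\sum_i\e_ix(i)$.

\begin{lemma}\label{elementary}
Let $I$ be finite, $A\subseteq\R^I$ nonempty, and $\xi\in[0,\infty)^I$ arbitrary.
\begin{enumerate}
\item[(a)] The quantity $\sh_t(A;\xi)$ is nondecreasing in $t$, $A$ and $\xi$, sublinear in $\xi$, and at most $t\,\xi(I)$. Also $\sh(\lambda A;\xi)=\lambda\sh(A;\xi)$ for $\lambda>0$.
\item[(b)] For $K\subseteq I$ we have $\sh_t(A;\xi\one_K)=\sh_t(P_KA;\xi)$.
\item[(c)] If $\s$ is $t$-shattered by $A$ and $A_\theta$ are the corresponding sets \eqref{Atheta}, then
\[
\sh_t(A;\xi)\ge\tfrac t2\,\xi(\s)+\min_\theta\sh_{t/2}(A_\theta;\xi).
\]
\item[(d)] Inequality \eqref{sh vs v} holds, and $\diam_\infty A\le\sh(A)\le2b(A)$.
\item[(e)] $\sh(A)\le5\gamma_1(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate, because the value of a cascade is linear in $\xi$ and the sets along a branch are disjoint. The definition also gives, in the situation of (c),
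\begin{equation}\label{glue}
\sh_t(A;\xi)\ge t\,\xi(\s)+\Ave_\theta\ \sh_{t/2}(P_{I\setminus\s}A_\theta;\xi).
\end{equation}

(b) A cascade in $P_KA$ is a cascade in $A$, which gives one inequality. For the other, we use induction on the depth of a cascade in $A$. Let its root be $(s,\s,h)$ with $s\le t$, and let $\s'=\s\cap K$. By induction, its value for the weights $\xi\one_K$ is at most
\[
s\,\xi(\s')+\Ave_\theta\ \sh_{s/2}(P_{K\setminus\s'}A_\theta;\xi).
\]
Dropping the constraints on $\s\setminus\s'$ enlarges $A_\theta$. Hence \eqref{glue}, applied to $P_KA$ and $\s'$, bounds this by $\sh_s(P_KA;\xi)$.

(c) By (a) and (b), $\sh_{t/2}(A_\theta;\xi)\le\sh_{t/2}(P_{I\setminus\s}A_\theta;\xi)+\frac t2\xi(\s)$. Now use \eqref{glue}.

(d) Cascades with one node give both lower bounds. Along any branch,
\[
t_k|\s_k|\le2\int_{t_k/2}^{t_k}v(A,t)\,dt,
\]
and these intervals do not overlap. This proves \eqref{sh vs v}. Next, condition on the signs $\theta=(\e_i)_{i\in\s}$ at the root of a cascade, and restrict the supremum in $b(A)$ to $A_\theta$. The levels average to zero, so
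\[
b(A)\ge\tfrac t2|\s|+\Ave_\theta\ b(P_{I\setminus\s}A_\theta).
\]
Since $b\ge0$, induction on the depth gives $\sh(A)\le2b(A)$.

(e) A cascade involves finitely many points, so we may assume that $A$ is finite. Take an optimal admissible sequence. Assign to each branch a point $x\in A$ that satisfies all the inequalities along it. Let $\Delta_m=\diam_\infty\cA_m(x)$, and let $N_m$ be the number of coordinates on the branch whose margin exceeds $\Delta_m$.

Two points in a cell of diameter $\Delta$ cannot have opposite signs at a node of margin greater than $\Delta$. So all branches whose points lie in a given cell of $\cA_m$ share their first $N_m$ signs, and have total probability at most $2^{-N_m}$. Therefore
\[
\P(N_m\ge k)\le2^{2^m-k},\qquad\E(N_m-2^{m+1})_+\le2^{-2^m}.
\]
Since $\sum_kt_k|\s_k|\le\sum_{m\ge1}\Delta_{m-1}N_m$, the value of the cascade is at most $4\gamma_1(A)+\diam_\infty A$.
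\end{proof}

Part (e) is the first inequality of Theorem \ref{main}. The third follows from (a) and (b), because $\xi\le\sum_j2^{j/4}\one_{\{i:J_i\ge j\}}$. The second occupies the next two sections.

A cascade survives any sufficiently small perturbation of the points once its margins are multiplied by a fixed factor smaller than $1$. Hence the shattering content of a finite set is lower semicontinuous in its points and in the weights. This, and monotone limits over finite subclasses, ensures measurability below.

\section{Shattering at one scale}\label{s:one}

\begin{theorem}\label{one scale}
Let $A\subset\R^n$ be a nonempty finite set with $1<\|x-y\|_\infty\le4$ for all distinct $x,y\in A$. For the weights \eqref{weights}, let
\[
M=\max\{\xi(\s):\ \s\text{ is $\tfrac13$-shattered by }A\}.
\]
Then $\E\,e^{-C_0M}\le1/|A|$.
\end{theorem}

\paragraph{Counting shattered sets}
Let $B$ be a nonempty subset of $\{1,\ldots,q\}^n$. We say that $B$ {\em shatters the pair} $(\s,h)$, where $h\in\{1,\ldots,q\}^\s$, if for every $\theta\in\{-1,1\}^\s$ some $x\in B$ satisfies $\theta_i(x(i)-h(i))\ge1$ on $\s$. The empty pair is always shattered. Put
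\[
Z_j(B)=\sum_{(\s,h)\text{ shattered}}2^{-j|\s|},\qquad\Psi(B)=\sum_{j\ge0}\log Z_j(B)<\infty .
\]
Let $N(B)$ be the largest size of a subset of $B$ whose points are at $\ell_\infty$ distance at least $3$ from each other.

\begin{lemma}\label{counting}
$\log N(B)\le4q\,\Psi(B)$.
\end{lemma}

\begin{proof}
We use induction on $n$; for $n=0$ both sides vanish. Let $B'$ be obtained from $B$ by deleting the first coordinate. For each value $y$ taken by this coordinate, let $B'_y\subseteq B'$ be obtained in the same way from $\{x\in B:x(1)=y\}$. Put $\Delta_y=\Psi(B')-\Psi(B'_y)\ge0$, and fix a $y$ with the smallest $\Delta_y$.

Two points with $|x(1)-y|\le1$ differ by at most $2$ in the first coordinate. Therefore
\[
N(B)\le N(B')+\sum_{z:\,|z-y|\ge2}N(B'_z).
\]
If the sum is empty, we are done, since $\Psi(B')\le\Psi(B)$. Otherwise $q\ge3$. Among the $z$ in the sum, fix one with the smallest $\Delta_z$, and call this value $\Delta$. Then $\Delta_y\le\Delta$. By the induction hypothesis,
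\begin{equation}\label{step}
\log N(B)\le4q\,\Psi(B')+\log(1+qe^{-4q\Delta})\le4q\,\Psi(B')+qe^{-5\Delta}.
\end{equation}

The numbers $\log(Z_j(B')/Z_j(B'_y))$ are nonnegative and have sum at most $\Delta$. The same holds for $z$. So the number of indices $j$ for which one of the two ratios exceeds $4/3$ is at most $2\Delta/\log(4/3)\le7\Delta$. Hence there is a $j\le7\Delta$ with
\[
Z_j(B'_y)\ge\tfrac34Z_j(B'),\qquad Z_j(B'_z)\ge\tfrac34Z_j(B').
\]
The pairs shattered by both $B'_y$ and $B'_z$ then contribute at least $\frac12Z_j(B')$ to $Z_j(B')$. Each of them extends to a pair shattered by $B$: add the first coordinate, with a level strictly between $y$ and $z$. The pairs shattered by $B'$ are also shattered by $B$. Thus $Z_j(B)\ge(1+2^{-j-1})Z_j(B')$, and
\[
\Psi(B)-\Psi(B')\ge\log(1+2^{-j-1})\ge2^{-j-2}\ge\tfrac14e^{-5\Delta}.
\]
Together with \eqref{step}, this completes the induction.
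\end{proof}

\paragraph{Random weights}
A family of sets is {\em hereditary} if it contains all subsets of its members.

\begin{lemma}\label{random weights}
Let $\cD$ be a nonempty hereditary family of subsets of $\{1,\ldots,n\}$, and let $p,\lambda>0$. Then
\[
\E\min_{\s\in\cD}\prod_{i\in\s}\Big(\frac{U_i}{(\lambda+1)p}\Big)^\lambda
\le\Big(\sum_{\s\in\cD}p^{|\s|}\Big)^{-\lambda}.
\]
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let
\[
\cD_0=\{\s\in\cD:1\notin\s\},\qquad\cD_1=\{\s\setminus\{1\}:1\in\s\in\cD\}.
\]
We may assume that $\cD_1$ is nonempty. Let $a_0,a_1$ be the sums of $p^{|\s|}$ over these families, and put $u=pa_1/a_0$ and $c=(\lambda+1)u$. Condition on $U_1$ and apply the induction hypothesis to each family. It remains to show that
\[
\E\min\big(1,(U_1/c)^\lambda\big)\le(1+u)^{-\lambda}.
\]
If $c\le1$, the left side equals $1-\lambda u$, and the inequality follows from convexity. If $c>1$, the left side equals $c^{-\lambda}/(\lambda+1)$, and
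\[
\Big(\frac{1+u}c\Big)^\lambda\le\Big(1+\frac1{\lambda+1}\Big)^\lambda\le e^{\lambda/(\lambda+1)}\le\lambda+1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{one scale}]
Let $B$ be the image of $A$ under $x\mapsto(\lfloor3x(i)\rfloor)_{i\le n}$. After an integer translation, $B\subseteq\{1,\ldots,13\}^n$, and $N(B)=|A|$. Let $\cD$ be the hereditary family of sets that are $\frac13$-shattered by $A$. If $B$ shatters $(\s,h)$, then $\s\in\cD$. Indeed, $\lfloor u\rfloor\le h-1$ implies $u<h$, and $\lfloor u\rfloor\ge h+1$ implies $u\ge h+1$. With $p_j=13\cdot2^{-j}$, Lemma \ref{counting} therefore gives
\[
\log|A|\le52\sum_{j\ge0}\log\sum_{\s\in\cD}p_j^{|\s|}.
\]
Since $\sum_{j\ge0}(j+1)^{-2}<2$, there is a $j$ such that
\[
\log|A|\le\lambda\log\sum_{\s\in\cD}p_j^{|\s|},\qquad\text{where }\lambda=104(j+1)^2.
\]
By Lemma \ref{random weights},
\[
\E\exp\Big(-\max_{\s\in\cD}\sum_{i\in\s}\lambda\log\frac{(\lambda+1)p_j}{U_i}\Big)\le\frac1{|A|}.
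\]
Now $\log u\le4u^{1/4}$ and $U_i^{-1/4}\le2\xi_i$. So the $i$th summand is at most $8\lambda((\lambda+1)p_j)^{1/4}\xi_i$. The coefficient of $\xi_i$ is bounded by an absolute constant $C_0$, uniformly in $j$.
\end{proof}

\section{Shattering at all scales}\label{s:all}

We now prove that $\gamma_1(T)\le C\,\E\sh(T;\xi)$. The same random weights must serve at all scales. This is why Theorem \ref{one scale} was stated as an exponential estimate.

\paragraph{Growth of the local content}
Fix a finite set $T\subset\R^n$ with more than one point. For an integer $k$ and $x\in T$, put
\[
r_k=2^{-k},\qquad\tau_k=\frac{r_k}{4C_0},\qquad T_k(x)=\{y\in T:\|y-x\|_\infty\le5r_k\},
\]
\[
W_k(x)=\sh_{r_k}(T_k(x);\xi),\qquad V_k(x)=-\tau_k\log\E\,e^{-W_k(x)/\tau_k}.
\]
The numbers $V_k(x)$ are not random. By Jensen's inequality,
\begin{equation}\label{V bounded}
0\le V_k(x)\le\E\sh(T;\xi).
\end{equation}

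\begin{lemma}[Growth Lemma]\label{growth}
Let $x,x_1,\ldots,x_\ell$ belong to a subset of $T$ of diameter at most $4r_k$. Assume that $\|x_a-x_{a'}\|_\infty>r_k$ for $a\ne a'$. Then
\[
V_k(x)\ge\tfrac14\tau_k\log\ell+\min_{a\le\ell}V_{k+7}(x_a).
\]
\end{lemma}

\begin{proof}
Let $\s$ be a set of maximal weight $M=\xi(\s)$ among those that are $(r_k/3)$-shattered by $\{x_1,\ldots,x_\ell\}$. By Theorem \ref{one scale}, $\E e^{-C_0M}\le1/\ell$.

Each ball $T_{k+7}(x_a)$ has radius $5r_k/128$ and lies in $T_k(x)$. Note that $\frac16-\frac5{128}\ge\frac18$. So if $x_a$ realizes a pattern on $\s$ with margin $r_k/3$, all points of this ball realize it with margin $r_k/4$, at the same level. Lemma \ref{elementary}(c) with $t=r_k/4$ now gives, for every value of the weights,
\[
W_k(x)\ge\tfrac18r_kM+\min_aW_{k+7}(x_a).
\]
We have $r_k/(8\tau_k)=C_0/2$ and $\tau_k=128\,\tau_{k+7}$. By the Cauchy--Schwarz and Jensen inequalities,
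\begin{align*}
\E e^{-W_k(x)/\tau_k}
&\le\big(\E e^{-C_0M}\big)^{1/2}\Big(\E\max_ae^{-2W_{k+7}(x_a)/\tau_k}\Big)^{1/2}\\
&\le\ell^{-1/2}\Big(\sum_a\E e^{-W_{k+7}(x_a)/\tau_{k+7}}\Big)^{1/128}\\
&\le\ell^{-1/2+1/128}\exp\Big(-\min_aV_{k+7}(x_a)/\tau_k\Big).
\end{align*}
Taking logarithms proves the lemma.
\end{proof}

\paragraph{Greedy partitions}
Choose $k_0$ so that $r_{k_0}<\diam_\infty T\le2r_{k_0}$. We construct nested partitions $\cC_k$ of $T$, $k\ge k_0$, whose cells have diameter at most $2r_k$. Let $\cC_{k_0}=\{T\}$.

Given a cell of $\cC_{k-1}$, choose in it a point $x_1$ that maximizes $V_{k+7}$. The first piece consists of the points of the cell within distance $r_k$ of $x_1$. Among the remaining points choose $x_2$ maximizing $V_{k+7}$, form the second piece from the remaining points within distance $r_k$ of $x_2$, and continue until the cell is exhausted. The pieces of all cells form $\cC_k$.

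Let $\ell_k(x)$ be the number of the piece that contains $x$. The point $x$ was still available when $x_1,\ldots,x_{\ell_k(x)}$ were chosen. Hence Lemma \ref{growth} gives
\[
\tfrac14\tau_k\log\ell_k(x)\le V_k(x)-V_{k+7}(x).
\]
Summing over $k$ and using \eqref{V bounded}, we obtain
\begin{equation}\label{labels}
\sum_{k>k_0}r_k\log\ell_k(x)\le C\,\E\sh(T;\xi)\qquad\text{for all }x\in T.
\end{equation}

\paragraph{From labels to an admissible sequence}
Put
\[
L_k(x)=\sum_{k_0<j\le k}\log_2\big(4\ell_j(x)^2\big).
\]
This function is constant on the cells of $\cC_k$. Since $\sum_\ell(4\ell^2)^{-1}<1/2$, the sum of $2^{-L_k}$ over all $k>k_0$ and all cells of $\cC_k$ is less than $1$. So, counting also $k=k_0$, there are at most $2^{2^m}$ pairs ($k$, cell of $\cC_k$) with $L_k\le2^m$.

Let $k_m(x)$ be the largest $k$ with $L_k(x)\le2^m$. Place $x$ and $y$ in the same cell of $\cA_m$ if $k_m(x)=k_m(y)$ and they lie in the same cell of $\cC_{k_m(x)}$. Then $|\cA_m|\le2^{2^m}$. Also $\cA_0=\{T\}$, because $L_{k_0+1}\ge2$. Finally, $\cA_{m+1}$ refines $\cA_m$, because a cell of $\cC_k$ determines the values of $L_j$ and the cells of $\cC_j$ for all $j\le k$.

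If $k_m(x)=k$, then $2^m<L_{k+1}(x)$ and $\diam_\infty\cA_m(x)\le2r_k$. Therefore
\[
\sum_{m\ge0}2^m\diam_\infty\cA_m(x)\le4\sum_{k\ge k_0}r_kL_{k+1}(x)
=16\sum_{j>k_0}r_j\log_2\big(4\ell_j(x)^2\big).
\]
By \eqref{labels}, this is at most $Cr_{k_0}+C\,\E\sh(T;\xi)$. Since $\xi_i\ge1$, we have $r_{k_0}<\diam_\infty T\le\sh(T;\xi)$. This completes the proof of Theorem \ref{main}.\qed

\section{Random processes}\label{s:processes}

\paragraph{Gaussian processes}
With suitable random weights, the supremum norm detects the Euclidean norm. Let $J'_i$ be independent copies of the $J_i$. Put $w_i=2^{J_i'/2}$ and $wx=(w_ix(i))_{i\le n}$. For $u\ge1$ we have $\P(w_i^2>u)\ge1/(2u)$. Hence, for every $s>0$,
\[
\P(\|wx\|_\infty\le s)\le\exp\big(-\|x\|_2^2/2s^2\big).
\]
Indeed, the probability vanishes if $\|x\|_\infty>s$, and otherwise it is at most $\prod_i(1-x(i)^2/2s^2)$. Thus
\begin{equation}\label{small ball}
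\P\big(\|x\|_2>a\|wx\|_\infty\big)\le e^{-a^2/2}\qquad\text{for all }x\in\R^n,\ a>0.
\end{equation}
Random distances of this kind were used by Marcus and Pisier \cite{MP}. We combine them with Fernique's device of working with the law of the maximizer (see \cite{T21}).

\begin{proposition}\label{g by gamma}
For every nonempty finite $T\subset\R^n$, we have $g(T)\le C\,\E\gamma_1(wT)$.
\end{proposition}

\begin{proof}
Let $D$ be the Euclidean diameter of $T$. By \eqref{small ball} with $a=2$, we have $D\le C\,\E\gamma_1(wT)$.

Take $\gv$ independent of $w$. Let $x^*$ maximize $\langle\gv,x\rangle$ over $T$, and let $\nu$ be its law. Let $(\cB_m)$ be an optimal admissible sequence for $T$ in the norm $\|wx\|_\infty$. It depends only on $w$. Let $\Delta_m$ be the diameter of $\cB_m(x^*)$ in this norm, so that $\sum_m2^m\Delta_m\le\gamma_1(wT)$.

Let $y_m$ be the barycenter of $\nu$ conditioned on $\cB_m(x^*)$. Then $y_0$ is constant and $y_m=x^*$ for large $m$. Hence
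\[
g(T)=\sum_{m\ge1}\E\langle\gv,y_m-y_{m-1}\rangle .
\]
Given $w$, the vector $y_m-y_{m-1}$ takes at most $2^{2^m}$ values, each of norm at most $D$. A standard Gaussian variable $\gv_1$ satisfies $\E(\gv_1-a)_+\le e^{-a^2/2}$ for $a\ge0$. Taking $a=2^{1+m/2}$ and summing over the possible values, we get
\begin{equation}\label{increment}
\E\langle\gv,y_m-y_{m-1}\rangle\le2^{1+m/2}\,\E\|y_m-y_{m-1}\|_2+2^{-2^m}D .
\end{equation}

Given $w$ and $x^*$, draw $x'$ from $\nu$ conditioned on $\cB_m(x^*)$. By Jensen's inequality,
\[
\E\|y_{m+1}-y_m\|_2\le\E\|x^*-y_m\|_2\le\E\|x^*-x'\|_2 .
\]
The event $\nu(\cB_m(x^*))<2^{-2^{m+1}}$ has probability at most $2^{-2^m}$. Outside it, the law of $(x^*,x',w)$ has density at most $2^{2^{m+1}}$ with respect to the product of $\nu$, $\nu$ and the law of $w$. So \eqref{small ball} with $a=3\cdot2^{m/2}$ gives
\[
\P\big(\|x^*-x'\|_2>3\cdot2^{m/2}\Delta_m\big)\le2^{-2^m}+2^{2^{m+1}}e^{-9\cdot2^{m-1}}\le2\cdot2^{-2^m}.
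\]
Thus $\E\|y_{m+1}-y_m\|_2\le3\cdot2^{m/2}\,\E\Delta_m+2\cdot2^{-2^m}D$. Substitute this into \eqref{increment} and sum over $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gaussian}]
We may assume that $T$ is finite. By Proposition \ref{g by gamma} and Theorem \ref{main}, $g(T)\le C\,\E\sh(wT;\xi)$, with $w$ and $\xi$ independent. The set $\s_{j,l}=\{i:J_i'=j,\ J_i=l\}$ is a random set of density $2^{-j-l-2}$. On it, $w_i=2^{j/2}$ and $\xi_i=2^{l/4}$. By Lemma \ref{elementary}(a),(b),
\[
\E\sh(wT;\xi)\le\sum_{j,l\ge0}2^{j/2+l/4}S(T,2^{-j-l-2})\le C\sum_{m\ge0}2^{m/2}S(T,2^{-m}).\qedhere
\]
\end{proof}

\paragraph{Stable processes}
Here the invariance of the Poisson process under thinning makes all the terms of the sum proportional.

\begin{proof}[Proof of Theorem \ref{stable}]
By monotone convergence we may assume that $F$ is finite. Since $p>1$, the series defining $Y_f$ converges in $L_1$. So $\E\max_fY_f=\lim_N\E\,b(P_{\{1,\ldots,N\}}A)$. A cascade uses finitely many coordinates, so $\sh(P_{\{1,\ldots,N\}}A)$ increases to $\sh(A)$. The lower bound now follows from Lemma \ref{elementary}(d).

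Let $\s\subseteq\N$ be an independent random set of density $2^{-j}$. The points $(\Gamma_i,X_i)$, $i\in\s$, taken in order, are distributed as $(2^j\Gamma_i,X_i)_{i\ge1}$. Hence $\E\sh(P_\s A)=2^{-j/p}\,\E\sh(A)$. Recall that $b(T)\le\sqrt{\pi/2}\,g(T)$ by Jensen's inequality. Theorem \ref{gaussian} gives
\[
\E\max_fY_f\le C\sum_{j\ge0}2^{j/2-j/p}\,\E\sh(A)\le\frac{C'}{2-p}\,\E\sh(A).\qedhere
\]
\end{proof}

\paragraph{Empirical processes}
We use the majorizing measure theorem \cite{T21} in the following form. Every finite class $F\subset L_2(\mu)$ has an admissible sequence $(\cA_m)$ with
\begin{equation}\label{mm}
\max_{f\in F}\sum_{m\ge0}2^{m/2}\diam_{L_2(\mu)}\cA_m(f)\le C\,G(F).
\end{equation}

\begin{proposition}\label{R by gamma}
For every class $F$, we have $R_n(F)\le C\sqrt n\,G(F)+C\,\E\gamma_1(F|_{2n})$.
\end{proposition}

\begin{proof}
We may assume that $F$ is finite. We use the double sample of Vapnik and Chervonenkis \cite{VC}. Let $Y=(Y_{i,\pm1})_{i\le n}$ consist of $2n$ independent points with law $\mu$. Let $\eta_i$ be further independent symmetric signs, and put $X_i=Y_{i,\eta_i}$ and $X_i'=Y_{i,-\eta_i}$. Then $X$, $X'$ and $\e$ are independent. We identify a function with the vector of its values on $Y$. For $u\in\R^{2n}$, write
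\[
\Lambda(u)=\sum_i\e_iu_{i,\eta_i},\qquad\|u\|_X^2=\sum_iu_{i,\eta_i}^2,\qquad\|u\|_{X'}^2=\sum_iu_{i,-\eta_i}^2 .
\]

{\bf Step 1: one vector.} For $a,a'\in[0,1]$,
\[
\tfrac12\big(e^{(a-2a')/3}+e^{(a'-2a)/3}\big)=e^{-(a+a')/6}\cosh\tfrac{a-a'}2
\le e^{-(a+a')/6+(a-a')^2/8}\le1 .
\]
Fix $u\in\R^{2n}$ and $r>0$. By the last display and Markov's inequality,
\[
\|u\|_X^2\le2\|u\|_{X'}^2+3r\|u\|_\infty^2
\]
with probability at least $1-e^{-r}$. By Hoeffding's inequality, $\Lambda(u)\le\sqrt{2r}\,\|u\|_X$ with probability at least $1-e^{-r}$. Thus
\begin{equation}\label{one vector}
\P_{\eta,\e}\big(\Lambda(u)>2\sqrt r\,\|u\|_{X'}+3r\|u\|_\infty\big)\le2e^{-r}.
\end{equation}

{\bf Step 2: the chain.} Take $(\cA_m)$ as in \eqref{mm}. Fix one function in each cell, and let $\pi_mf$ be the one in $\cA_m(f)$. Write $f_0=\pi_0f$. Let $(\cB_m)$ be an admissible sequence for $F$ that attains $\gamma_1(F|_Y)$, where $F|_Y$ is the trace of $F$ on $Y$. It depends only on $Y$. Let $\Delta_m(f)$ be the diameter of $\cB_m(f)$ in the supremum norm on $Y$.

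At each point of $Y$, the values of the members of $\cB_m(f)$ span an interval. Define $y_mf$ at this point to be the number in the interval closest to the value of $\pi_mf$. The interval contains the value of $f$, so
\[
|f-y_mf|\le|f-\pi_mf|\quad\text{on }Y.
\]
Also $y_0f=f_0$, and $y_mf=f$ for large $m$. Put $u_m(f)=y_mf-y_{m-1}f$. Since the intervals are nested,
\[
\|u_m(f)\|_\infty\le\Delta_{m-1}(f),\qquad|u_m(f)|\le|f-\pi_mf|+|f-\pi_{m-1}f| .
\]
Given $Y$, the vector $u_m(f)$ is determined by the two cells $\cA_m(f)$ and $\cB_m(f)$. So it takes at most $2^{2^{m+1}}$ values.

Let $\zeta$ be the least $s\ge1$ such that, for all $m\ge1$ and $f\in F$,
\[
\Lambda(u_m(f))\le12s\big(2^{m/2}\|u_m(f)\|_{X'}+2^m\|u_m(f)\|_\infty\big).
\]
By \eqref{one vector} with $r=s2^{m+2}$ and the union bound, $\P(\zeta>s\mid Y)\le Ce^{-s}$ for $s\ge1$. Hence $\E(\zeta^2\mid Y)\le C$.

{\bf Step 3: the maximizer.} Let $f^*$ maximize $\sum_i\e_if(X_i)$, with ties broken by a fixed order on $F$. Summing along the chain,
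\[
\Lambda(f^*-f_0)\le C\zeta\big(Q+\gamma_1(F|_Y)\big),\qquad Q=\sum_{m\ge0}2^{m/2}\|f^*-\pi_mf^*\|_{X'}.
\]
The function $f^*$ depends only on $(X,\e)$, so it is independent of $X'$. Minkowski's inequality and \eqref{mm} give
\[
\E(Q^2\mid X,\e)^{1/2}\le\sqrt n\sum_m2^{m/2}\|f^*-\pi_mf^*\|_{L_2(\mu)}\le C\sqrt n\,G(F).
\]
So $\E\,\zeta Q\le C\sqrt n\,G(F)$ by the Cauchy--Schwarz inequality. Conditioning on $Y$ gives $\E\,\zeta\gamma_1(F|_Y)\le C\,\E\gamma_1(F|_{2n})$. Since $\E\Lambda(f_0)=0$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{averages}]
Write $S_n=S_n(F)$ and $S_0=0$. By Lemma \ref{elementary}(a),(b), this sequence is nondecreasing and subadditive. Hence $S_N\le(1+N/m)S_m$ and $S_N\le NS_1$ for all $N\ge0$ and $m\ge1$.

We have $\E\,S(F|_n,2^{-j})=\E S_N$, where $N$ is binomial with parameters $n$ and $2^{-j}$. If $2^j\le n$, let $m$ be the power of $2$ with $m\le n2^{-j}<2m$. Then $\E S_N\le3S_m$. If $2^j>n$, then $\E S_N\le n2^{-j}S_1$. Thus, for $\beta=1/4$ and $\beta=1/2$,
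\begin{equation}\label{thinning}
\sum_{j\ge0}2^{\beta j}\,\E\,S(F|_n,2^{-j})\le C\sum_{1\le2^j\le n}(n/2^j)^\beta S_{2^j}.
\end{equation}
Now \eqref{R1} follows from Lemma \ref{elementary}(d), Theorem \ref{gaussian} and \eqref{thinning}. Likewise, Theorem \ref{main} and \eqref{thinning} give
\begin{equation}\label{gamma by S}
\E\gamma_1(F|_n)\le C\sum_{1\le2^j\le n}(n/2^j)^{1/4}S_{2^j}(F).
\end{equation}
In both cases one argues for finite subclasses and passes to the limit. Combining \eqref{gamma by S} with Proposition \ref{R by gamma} and $S_{2m}\le2S_m$, we obtain \eqref{R2}.

The upper bound in \eqref{R3} follows by summing a geometric series in \eqref{R2}. The lower bound follows from $S_n\le2R_n(F)$ and from $G(F)\le\liminf_nR_n(F)/\sqrt n$. The latter is the finite dimensional central limit theorem, applied to finite subclasses.
\end{proof}

\section{The limit theorems}\label{s:limit}

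\paragraph{The central limit theorem}
Let $F_\delta=\{f-f':f,f'\in F,\ \|f-f'\|_{L_2(\mu)}\le\delta\}$. We recall the standard equicontinuity criterion; see \cite[Theorem 14.6]{LT} and \cite[Sections 2.1 and 2.3]{VW}.

\begin{fact}\label{criterion}
A countable class $F$, bounded in $L_2(\mu)$, is $\mu$-Donsker if and only if it is totally bounded in $L_2(\mu)$ and
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ R_n(F_\delta)/\sqrt n=0 .
\]
If $F$ is $\mu$-pregaussian, then it is totally bounded in $L_2(\mu)$ and $G(F_\delta)\to0$ as $\delta\to0$.
\end{fact}

The following is a fuller form of Theorem \ref{clt}.

\begin{theorem}\label{clt full}
The following are equivalent:
\begin{enumerate}
\item[(i)] $F$ is $\mu$-Donsker;
\item[(ii)] $F$ is $\mu$-pregaussian and $\sh(F|_n)/\sqrt n\to0$;
\item[(iii)] $F$ is $\mu$-pregaussian and $\gamma_1(F|_n)/\sqrt n\to0$.
\end{enumerate}
In (ii) and (iii), convergence may be understood either in probability or in mean.
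\end{theorem}

For classes of sets, $\gamma_1(F|_n)$ is equivalent to the logarithm of the number of traces. So (ii) and (iii) extend the two forms of the classical criterion. Condition (iii) is the closer one to existing theory, in view of Talagrand's lower bound for exponential processes by $\gamma_1$ (see \cite{T21}). The main point is the sufficiency of (ii).

\begin{proof}
We first show that the two modes of convergence agree. Let $\Phi_n$ be either $\sh(F|_n)$ or $\gamma_1(F|_n)$, and assume that $\Phi_n/\sqrt n\to0$ in probability. Neither functional increases under coordinate projections. So $\Phi_{Km}$ dominates the maximum of $K$ independent copies of $\Phi_m$. Given $a>0$, for all large $m$ and all integers $K\ge1$ we therefore have
\[
\P(\Phi_m\le a\sqrt{Km})^K\ge\P(\Phi_{Km}\le a\sqrt{Km})\ge\tfrac12 .
\]
Thus $\P(\Phi_m>a\sqrt{Km})\le1/K$, and integration gives $\E\Phi_m\le Ca\sqrt m$. This proves convergence in mean. By monotonicity in $m$, all the expectations $\E\Phi_m$ are finite.

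We shall use twice a consequence of \eqref{gamma by S}. If all $S_n(F)$ are finite, then
\begin{equation}\label{limsup}
\limsup_n\frac{\E\gamma_1(F|_n)}{\sqrt n}\le C\limsup_n\frac{S_n(F)}{\sqrt n}.
\end{equation}
Indeed, the coefficient of $S_{2^j}/2^{j/2}$ in the bound for $\E\gamma_1(F|_n)/\sqrt n$ is $C(2^j/n)^{1/4}$. These coefficients have a bounded sum, and each tends to zero with $n$.

(ii)$\Leftrightarrow$(iii). This follows from \eqref{limsup} and Lemma \ref{elementary}(e).

(iii)$\Rightarrow$(i). By \eqref{gamma rules}, $\gamma_1(F_\delta|_{2n})\le6\gamma_1(F|_{2n})$, and the expectation of the right side is $o(\sqrt n)$. Proposition \ref{R by gamma}, applied to $F_\delta$, gives
\[
\limsup_nR_n(F_\delta)/\sqrt n\le C\,G(F_\delta).
\]
By Fact \ref{criterion}, $F$ is $\mu$-Donsker.

(i)$\Rightarrow$(iii). A Donsker class is pregaussian. Fix a small $\delta>0$ and a finite $\delta$-net $N\subseteq F$ in $L_2(\mu)$. Then $F\subseteq N+F_\delta$, so by \eqref{gamma rules}
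\[
\gamma_1(F|_n)\le C\log(2|N|)\max_{f\in N}\max_{i\le n}|f(X_i)|+3\gamma_1(F_\delta|_n).
\]
The first term has expectation $o(\sqrt n)$, because $N$ is a finite subset of $L_2(\mu)$. For the second, recall that $S_n(F_\delta)\le2R_n(F_\delta)$. By Fact \ref{criterion} and monotonicity in $n$, these numbers are finite when $\delta$ is small. So \eqref{limsup}, applied to $F_\delta$, yields
\[
\limsup_n\frac{\E\gamma_1(F|_n)}{\sqrt n}\le C\limsup_n\frac{R_n(F_\delta)}{\sqrt n}.
\]
Let $\delta\to0$ and use Fact \ref{criterion} again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
A set of indices shattered by $F|_n$ corresponds to distinct points of $\Omega$. So $v(F|_n,t)\le\min(v(F,t),n)$. Given $a>0$, choose $t_0$ so that $v(F,t)\le a^2/t^2$ for $t\le t_0$. If $F$ is bounded by $K$, then \eqref{sh vs v} gives
\[
\sh(F|_n)\le2\int_0^\infty\min(a^2/t^2,n)\,dt+4K\,v(F,t_0)=4a\sqrt n+O(1).
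\]
So the second condition of Theorem \ref{clt} holds for every $\mu$.
\end{proof}

\paragraph{The law of large numbers}
Here only inequality \eqref{R1} is needed.

\begin{proof}[Proof of Corollary \ref{rates}]
Let $D_n$ be the expectation in the statement. Since $F$ is bounded in $L_2(\mu)$, the symmetrization inequalities \cite[Lemma 6.3]{LT} give
\[
D_n\le4R_n(F)+O(\sqrt n),\qquad R_n(F)\le2D_n+O(\sqrt n).
\]
So we may replace $D_n$ by $R_n(F)$. For $\alpha>1/2$ we have $\sum_{2^j\le n}(n/2^j)^{1/2}2^{j\alpha}=O(n^\alpha)$, and any fixed number of terms contributes $o(n^\alpha)$. Both assertions now follow from \eqref{R1}.
\end{proof}

\paragraph{Optimality of the criterion}
The Gaussian condition in Theorem \ref{clt} cannot be omitted. Let $F$ consist of the indicators of the finite subsets of $\{2,3,\ldots\}$, and let $\mu\{i\}$ be proportional to $(i\log i)^{-2}$. This class is not pregaussian, since $\sum_i\sqrt{\mu\{i\}}=\infty$. Yet $S_n(F)\le2\sum_i\min(1,n\mu\{i\})=o(\sqrt n)$.

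The next example shows that the combinatorial condition cannot be omitted either. Nor can it be replaced by any condition on the families of shattered sets.

\begin{proposition}\label{example}
There are a probability measure $\mu$ on a countable set and two $\mu$-pregaussian classes $F$ and $H$ of $[0,1]$-valued functions with the following properties. For every $t>0$, the classes $F$ and $H$ have the same $t$-shattered sets. The class $F$ is $\mu$-Donsker, and $H$ is not.
\end{proposition}

\begin{proof}
Let $L$ run over $4,16,64,\ldots$ For $1\le k\le L$, put
\[
n_L=L^216^L,\qquad t_k=2^{-k},\qquad v_{L,k}=2^k4^L,\qquad\text{so that }\ t_kv_{L,k}=\sqrt{n_L}/L .
\]
Take disjoint blocks $\Omega_{L,k}$, each consisting of $M_L$ points of equal mass, with $\mu(\Omega_{L,k})=v_{L,k}/n_L$. The large numbers $M_L$ are chosen below. The total mass of the blocks is less than $1$, and we put the rest on one extra point.

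Call $E\subseteq\bigcup_k\Omega_{L,k}$ {\em $L$-thin} if $|E\cap\Omega_{L,k}|\le v_{L,k}$ for all $k$. Define
\begin{align*}
F_L&=\Big\{t_k\one_E:\ 1\le k\le L,\ E\text{ is $L$-thin},\ E\subseteq\bigcup_{l\le k}\Omega_{L,l}\Big\},\\
H_L&=\Big\{\sum_{k\le L}t_k\one_{E\cap\Omega_{L,k}}:\ E\text{ is $L$-thin}\Big\},
\end{align*}
and let $F=\bigcup_LF_L$ and $H=\bigcup_LH_L$. Both classes are sequences tending to $0$ in $L_2(\mu)$.

For either class, a nonempty set $\s$ is $t$-shattered exactly when, for some $L$, it is $L$-thin and lies in the union of the blocks $\Omega_{L,k}$ with $t_k\ge t$. This is necessary because the functions are nonnegative, so some member of the class must be at least $t$ on all of $\s$. It is sufficient because one can take the level $t/2$ and let $E$ run over the subsets of $\s$.

{\bf The class $F$.} Put
\[
s_\omega=\sum_{i\le n}\e_i\one_{\{X_i=\omega\}},\qquad Q_l=\Big(v_{L,l}\sum_{\omega\in\Omega_{L,l}}s_\omega^2\Big)^{1/2}.
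\]
Then $t_l^2\,\E Q_l^2=n/L^2$. For $f=t_k\one_E\in F_L$, the Cauchy--Schwarz inequality gives
\[
\Big|\sum_{i\le n}\e_if(X_i)\Big|\le t_k\sum_{l\le k}Q_l\le2\max_{l\le L}t_lQ_l\le2\Big(\sum_{l\le L}t_l^2Q_l^2\Big)^{1/2}.
\]
So the expected supremum over $F_L$ is at most $2\sqrt{n/L}$. Given $L_0$ and a small enough $\delta$, two distinct members of $F$ at distance at most $\delta$ both lie in $\bigcup_{L\ge L_0}F_L$. Hence $R_n(F_\delta)/\sqrt n\le4\sum_{L\ge L_0}L^{-1/2}$ for all $n$. By Fact \ref{criterion}, $F$ is Donsker.

{\bf The class $H$.} We have
\[
\E\max_{f\in H_L}|\W(f)|\le\sum_{k\le L}t_kv_{L,k}\,\E\max_{\omega\in\Omega_{L,k}}|\W(\one_{\{\omega\}})|
\le C\sqrt{n_L\log(2M_L)/M_L},
\]
which is at most $1/L$ if $M_L$ is large. Then $\W$ almost surely tends to $0$ along the sequence $H$, and so does $\W(f)-\W(1)\,\mu f$. Hence $H$ is pregaussian.

Now take $n=n_L$. Let $N_k$ be the number of distinct points of $\Omega_{L,k}$ in the sample. As $M_L\to\infty$, its law tends to the binomial law with $n$ trials and mean $v_{L,k}$. So $\E\min(N_k,v_{L,k})\ge v_{L,k}/2$ for all $k\le L$ if $M_L$ is large. The members of $H_L$ can be chosen independently on different blocks. Hence there is a cascade in $H|_n$ whose $k$th step shatters $\min(N_k,v_{L,k})$ sample points of $\Omega_{L,k}$ with margin $t_k$. Therefore
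\[
S_{n_L}(H)\ge\tfrac12\sum_{k\le L}t_kv_{L,k}=\tfrac12\sqrt{n_L}.
\]
By Theorem \ref{clt full}, $H$ is not Donsker.
\end{proof}

\end{document}
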